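\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\def\R{\mathbb R}
\def\G{\mathbb G}
\def\V{\mathcal V}
\def\eps{\varepsilon}

\title[Observability on Engel nilmanifolds]{Observability of the Schr\"odinger equation on Engel nilmanifolds through resolvent estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Schr\"odinger equation on a compact quotient of the Engel group is observable in large time under a geometric control condition, and is not observable in small time. The sub-Laplacian $\Delta$ has step three, but it satisfies a resolvent estimate of the same order as in step two. As a result, the critical exponent for the equation $i\partial_tu-(-\Delta)^su=0$ is $s=1$, and not the value $3/2$ suggested by the step.

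The gain comes from dispersion along abnormal curves. To establish it, we show that every eigenvalue of the Montgomery family of quartic oscillators has a unique critical point, which is a nondegenerate minimum. This was conjectured by Helffer and L\'eautaud.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Motivation}
Let $L$ be a nonnegative self-adjoint operator on $L^2(M)$, where $M$ is a compact manifold, and let $\omega\subset M$ be open. The equation $i\partial_tu=Lu$ is \emph{observable} from $\omega$ in time $T$ if
\[
\|u_0\|_{L^2(M)}^2\le C\int_0^T\|e^{-itL}u_0\|_{L^2(\omega)}^2\,dt\qquad\text{for all }u_0\in L^2(M).
\]
This is equivalent to exact controllability from $\omega$ in time $T$.

When $-L$ is a sub-Laplacian of step two, waves travel at finite speed in the direction of the brackets, and observability requires a minimal time. This was shown by Burq and Sun \cite{BS} for the Grushin operator, and by Fermanian Kammerer and Letrouit \cite{FL} for nilmanifolds of Heisenberg type. For Baouendi--Grushin operators of step $k$, Letrouit and Sun \cite{LS} proved a resolvent estimate with cost $h^{-k}$, and found that $i\partial_tu=L^su$ is observable from a strip in some time exactly when $2s\ge k$. In step three, their Schr\"odinger equation is therefore never observable. See \cite{Let} for a survey.

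The extension of this theory to graded groups of higher step is raised in \cite{FL}. To our knowledge it has remained open even for the simplest one, the Engel group, where the available results \cite{LL} give approximate controllability with an exponential cost. We treat this case here. The answer is not the one that the step suggests.

The Engel group $\G$ is $\R^4$ with a group law for which the fields
\begin{equation}\label{e:fields}
X_1=\partial_{x_1},\quad X_2=\partial_{x_2}+x_1\partial_{x_3}+\tfrac12x_1^2\partial_{x_4},\quad X_3=\partial_{x_3}+x_1\partial_{x_4},\quad X_4=\partial_{x_4}
\end{equation}
are left-invariant. The nonzero brackets are $[X_1,X_2]=X_3$ and $[X_1,X_3]=X_4$. We fix a cocompact lattice $\Gamma$, equip $M=\Gamma\backslash\G$ with the Haar measure, and set
\[
D_j=-iX_j,\qquad L=-\Delta=D_1^2+D_2^2 .
\]
Let $h_j$ be the principal symbol of $D_j$. The \emph{normal geodesics} are the projections to $M$ of the Hamiltonian trajectories of $h_1^2+h_2^2$ on the level $\{h_1^2+h_2^2=1\}$. The \emph{abnormal curves} are the orbits of $X_2$.

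\subsection{Main results}
Our geometric control condition involves two planes of directions, in addition to the geodesics.

\begin{definition}
An open set $\omega\subset M$ satisfies (GC) if it meets every normal geodesic, and every orbit of every nonzero vector field in
\[
(\R X_2+\R X_3)\cup(\R X_2+\R X_4).
\]
\end{definition}

\begin{remark}
Condition (GC) holds whenever $M\setminus\omega$ is contained in a simply connected open subset of $M$, for instance when it is an embedded closed ball of any size. Indeed, a curve avoiding $\omega$ then lifts to a bounded curve in $\G$, whereas all the curves in (GC) have unbounded lifts. This is clear for the orbits. Along a normal geodesic the $h_j$ are bounded, because $h_1^2+h_2^2$, $h_4$ and $h_3^2-2h_2h_4$ are conserved. The dilation field $\mathcal Z=x_1\partial_{x_1}+x_2\partial_{x_2}+2x_3\partial_{x_3}+3x_4\partial_{x_4}$ satisfies $[\Delta,\mathcal Z]=2\Delta$, so its symbol grows linearly along the geodesic, which must then be unbounded.
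\end{remark}

We begin with the resolvent estimate.

\begin{thm}\label{t:res}
If $\omega$ satisfies \textup{(GC)}, there is $C>0$ such that for all $E\in\R$ and $u\in D(L)$,
\[
\|u\|_{L^2(M)}\le C\big(\|u\|_{L^2(\omega)}+\|(L-E)u\|_{L^2(M)}\big).
\]
\end{thm}

With $E=h^{-2}$, the last term is $h^{-2}\|(h^2\Delta+1)u\|$. The cost is thus $h^{-2}$, to be compared with $h^{-3}$ for the operator of step three in \cite{LS}. For the evolution equations we obtain the following trichotomy.

\begin{thm}\label{t:obs}
Assume that $\omega$ satisfies \textup{(GC)} and $\overline\omega\ne M$. Let $s>0$ be real, and consider the equation $i\partial_tu=L^su$.
\begin{enumerate}
\item If $s>1$, it is observable from $\omega$ in every time $T>0$.
\item If $s=1$, there is $T_{\inf}\in(0,\infty)$ such that it is observable from $\omega$ for $T>T_{\inf}$ and not for $T<T_{\inf}$.
\item If $s<1$, it is not observable from $\omega$ in any time.
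\end{enumerate}
\end{thm}

The positive statements use only (GC), and the negative ones use only $\overline\omega\neq M$. We do not compute $T_{\inf}$, and we do not claim that (GC) is necessary.

\begin{cor}\label{c:dis}
Assume that $\omega$ satisfies \textup{(GC)}.
\begin{enumerate}
\item For $s>1$, the equation $\partial_tu+L^su=\mathbf 1_\omega g$ is null-controllable in every positive time.
\item Let $0\le q\in L^\infty(M)$ with $\inf_\omega q>0$. The solutions of $\partial_t^2u+Lu+q\partial_tu=0$ satisfy, for $t\ge1$,
\[
\|L^{1/2}u(t)\|+\|\partial_tu(t)\|\le Ct^{-1/2}\big(\|u(0)\|_{D(L)}+\|\partial_tu(0)\|_{D(L^{1/2})}\big).
\]
\end{enumerate}
\end{cor}

In the generic irreducible representations of $\G$, the operator $L$ is a multiple of the Montgomery operator \cite{Mo}
\[
H(\alpha)=-\frac{d^2}{dx^2}+\Big(\frac{x^2}2-\alpha\Big)^2\quad\text{on }L^2(\R),\qquad\alpha\in\R .
\]
Its eigenvalues $\mu_0(\alpha)<\mu_1(\alpha)<\cdots$ are simple and analytic in $\alpha$. The proof of Theorem \ref{t:res} requires a uniform version of the next result.

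\begin{thm}\label{t:mont}
For every $n\ge0$, the function $\mu_n$ has exactly one critical point, and $\mu_n''>0$ at this point.
\end{thm}

The case $n=0$ is due to Helffer \cite{He}. Helffer and L\'eautaud \cite{HL} proved the result for large $n$, gave a numerically assisted proof for $n=1$, and conjectured it for all $n$. Our argument treats all $n$ at once and uses no numerical input.

\subsection{Comments and sketch of proof}
At energy $h^{-2}$, the frequency $D_4$ can be as large as $h^{-3}$. Such states are almost at rest in the direction $X_4$, as in \cite{LS}. They do, however, move along the abnormal curves, with a speed of order $h^{-1}\mu_n'(\alpha)$. Where this speed vanishes, they disperse along these curves like a one-dimensional particle of inverse mass $\mu_n''(\alpha)$, which does not depend on $h$.

This picture is not new. The speed $\mu_n'$ appears in the work of Colin de Verdi\`ere and Letrouit \cite{CL} on the Martinet case. Benedetto \cite{Be} described both the transport and the dispersion by semiclassical measures on the Engel group. For the underlying harmonic analysis, see \cite{BBGL}. Observability requires control of all the bands $\mu_n$ and of all the intermediate scales of $D_4$, uniformly.

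We follow the method of \cite{LS}. We take a sequence of quasimodes that is invisible from $\omega$, localize it with operators that commute with $L$, and rule out each regime separately. In the degenerate regimes this is done by a commutator, whose multiplier is estimated by subellipticity. There are three regimes:
\begin{itemize}
\item In the geodesic regime (Section \ref{s:geo}), semiclassical measures suffice.
\item In the Landau regime (Section \ref{s:landau}), $D_3$ dominates the fast motion. We replace the dilation multiplier of \cite{LS} by a second-order operator built on the Casimir of $\G$. We then average out the fast rotation, as is done for contact structures in \cite{CHT}.
\item In the abnormal regime, a commutator handles the states with nonzero drift (Section \ref{s:drift}). For the others (Section \ref{s:zero}), we show that the joint spectrum lies near a convex curve, and we use holomorphic extension in directions normal to this curve.
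\end{itemize}

Theorem \ref{t:res} is proved in Section \ref{s:res}. Theorem \ref{t:obs} and Corollary \ref{c:dis} are proved in Sections \ref{s:pos} and \ref{s:neg}. Section \ref{s:mont}, on the Montgomery operator, is independent of the others.

\section{Proof of Theorem \ref{t:res}}\label{s:res}

Norms and inner products are those of $L^2(M)$. For $f\in C^\infty(M)$ we write $f_j=X_jf$ and $f_{ij}=X_iX_jf$. We fix $b\in C^\infty(M;[0,1])$ with $\{b>0\}=\omega$. We shall often use the following fact: a finite complex measure which vanishes on $\omega$, and is invariant under a flow whose orbits all meet $\omega$, is zero.

\subsection{Localization and a priori estimates}
We have
\[
i[D_j,f]=f_j,\qquad i[D_1,D_2]=D_3,\qquad i[D_1,D_3]=D_4 .
\]
Hence $D_4$ and the Casimir operator
\[
\Omega=D_3^2-2D_2D_4
\]
commute with every $D_j$. The operator
\[
N^2:=L+\tfrac12\Omega+D_4^2=D_1^2+(D_2^2-D_2D_4+D_4^2)+\tfrac12D_3^2
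\]
is nonnegative and elliptic, with analytic coefficients. Its square root $N$ is a pseudodifferential operator of order one, so $[N,b]$ is bounded. The operators $L,D_4,\Omega,N$ have a common orthonormal basis of real-analytic eigenfunctions. By the \emph{spectrum} of a function we mean the set of joint eigenvalues present in its expansion.

We use the maximal subelliptic estimates of Rothschild and Stein \cite{RS}:
\begin{equation}\label{e:RS}
\|D_{i_1}\cdots D_{i_{2m}}v\|\le C_m\|(1+L)^mv\|,\qquad i_1,\dots,i_{2m}\in\{1,2\}.
\end{equation}
In particular, $L$ has compact resolvent.

Call a sequence $u=(u_k)$ \emph{hidden} if $\|u_k\|=1$, $\|bu_k\|\to0$, and $|L-E_k|\le\eps_k$ on the spectrum of $u_k$, for some $E_k\in\R$ and $\eps_k\to0$. It suffices to prove that there is no hidden sequence. Indeed, there are then $\eps,C>0$ such that $\|\Pi v\|\le C\|b\Pi v\|$ for all the projectors $\Pi=\mathbf 1_{[E-\eps,E+\eps]}(L)$. Since $\|(1-\Pi)v\|\le\eps^{-1}\|(L-E)v\|$, Theorem \ref{t:res} follows. This is the wave packet criterion of \cite{RTTT}.

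Suppose that $u$ is hidden. From now on we omit the index $k$ and pass to subsequences freely. We have $E\to\infty$, since otherwise a subsequence would converge to a nonzero analytic function vanishing on $\omega$.

\begin{lemma}\label{l:loc}
Let $u$ be hidden and let $R\to\infty$. There is a hidden sequence whose spectrum is contained in that of $u$, and on whose spectrum each of $N$ and $D_4$ varies by at most $R$.
\end{lemma}

\begin{proof}
Let $A$ be $N$ or $D_4$, so that $\|[e^{itA},b]\|\le C|t|$. Take a real $\chi\in C_c^\infty((-\frac12,\frac12))$ with $\int\chi^2=1$, and set $\chi_r=R^{-1/2}\chi((A-r)/R)$. Then $\int\|\chi_rv\|^2dr=\|v\|^2$ for all $v$. By Fourier inversion and Plancherel's formula in $r$,
\[
\int\|[\chi_r,b]u\|^2dr=\frac R{2\pi}\int|\widehat\chi(Rt)|^2\,\|[e^{itA},b]u\|^2dt\le CR^{-2}.
\]
Hence $\int\|b\chi_ru\|^2dr\le(2\|bu\|^2+CR^{-2})\int\|\chi_ru\|^2dr$. For some $r$ we therefore have $\chi_ru\ne0$ and $\|b\chi_ru\|=o(\|\chi_ru\|)$. We normalize $\chi_ru$ and repeat the argument with the other operator.
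\end{proof}

Apply the lemma with $R=E^{1/4}$. After changing $E$ by at most $\eps$ and doubling $\eps$, we can choose a point $(E,\tau,\Omega_0,\Lambda)$ in the spectrum of $u$, for the operators $(L,D_4,\Omega,N)$. Then $u$ belongs to the space $\V$ spanned by the joint eigenfunctions with
\[
|L-E|\le\eps,\qquad|D_4-\tau|\le R,\qquad|N-\Lambda|\le R .
\]
We have
\[
\Lambda^2=E+\tfrac12\Omega_0+\tau^2,\qquad \sqrt E+|\tau|+|\Omega_0|^{1/2}\lesssim\Lambda,
\]
and $\|\Omega-\Omega_0\|\lesssim R\Lambda$ on $\V$. By \eqref{e:RS}, $|\Omega_0|\lesssim E^2$ and $\Lambda\lesssim E^{3/2}$. Setting
\[
\sigma=\big(|\Omega_0|+\sqrt E\,\Lambda\big)^{1/2},
\]
we obtain
\begin{equation}\label{e:sizes}
\sqrt E\lesssim\sigma\lesssim\min(E,\Lambda),\qquad\Lambda\le\sigma^2/\sqrt E\lesssim\sqrt E\,\sigma .
\end{equation}
We give $D_1$ and $D_2$ the \emph{weight} $\sqrt E$, $D_3$ the weight $\sigma$, and $D_4$ the weight $\Lambda$. The weight of a monomial $fD_{i_1}\cdots D_{i_m}$, where $f\in C^\infty(M)$, is the product of the weights of the $D_{i_j}$.

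\begin{lemma}\label{l:weight}
If $P$ is a monomial of weight $w$, then $|\langle Pv,v'\rangle|\le Cw\|v\|\|v'\|$ for all $v,v'\in\V$. The constant depends only on $m$ and on finitely many derivatives of $f$.
\end{lemma}

\begin{proof}
Exchanging two adjacent factors produces a shorter monomial, whose weight is $O(w)$ by \eqref{e:sizes}. By induction on $m$, we may therefore assume $P=fWD_3^lD_4^{l'}$, where $W$ is a word in $D_1,D_2$.

Now $D_3^2=\Omega+2D_2D_4$, and the operators $\Omega$ and $D_4$ preserve $\V$, with norms $O(\sigma^2)$ and $O(\Lambda)$. Since $\sqrt E\Lambda\le\sigma^2$, we are reduced to $l\le1$ and $l'=0$. In this case $|\langle Pv,v'\rangle|\le\|D_3^lv\|\,\|W^*(\bar fv')\|$. We have
\[
\|D_3v\|^2=\langle(\Omega+2D_2D_4)v,v\rangle\lesssim\sigma^2\|v\|^2.
\]
Finally $\|W^*(\bar fv')\|\lesssim E^{|W|/2}\|v'\|$, by the Leibniz rule and \eqref{e:RS} applied to words of the form $W'^*W'$.
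\end{proof}

Since $(L-E)u\in\V$ has norm at most $\eps$, it follows that
\begin{equation}\label{e:virial}
\langle[L,P]u,u\rangle=O(\eps w)
\end{equation}
whenever $P$ is a sum of monomials of weight $O(w)$.

Along a subsequence, we are in one of the following regimes:
\begin{itemize}
\item[(G)] $\Lambda=O(\sqrt E)$;
\item[(L)] $\Lambda/\sqrt E\to\infty$ and $|\Omega_0|/(\sqrt E\Lambda)\to\infty$;
\item[(A)] $\Lambda/\sqrt E\to\infty$ and $\Omega_0=O(\sqrt E\Lambda)$.
\end{itemize}
A further use of Lemma \ref{l:loc} with a smaller $R$ moves $\Lambda$ by $O(E^{1/4})$ and $\Omega_0$ by $O(E^{1/4}\Lambda)$. It therefore does not change the regime.

\subsection{Geodesic regime}\label{s:geo}
Assume (G) and set $h=E^{-1/2}$. The sequence $h^2N^2u$ is bounded and $N^2$ is elliptic, so any semiclassical measure of $u$ is a probability measure on $T^*M$. Since $(h^2L-1)u=o(h)$, this measure is carried by $\{h_1^2+h_2^2=1\}$ and is invariant under the Hamiltonian flow \cite[Chapter 5]{Zw}. It vanishes above $\omega$, which contradicts (GC).

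\subsection{Landau regime}\label{s:landau}
Assume (L). Since $0\le\|D_3u\|^2=\Omega_0+O(\sqrt E\Lambda)$, we have $\Omega_0>0$. Set
\[
\kappa=\sqrt E\Lambda/\sigma^2\to0,\qquad\Theta=D_3/\sigma,\qquad Z=D_1+iD_2 .
\]
We have $\Theta^2-1=\sigma^{-2}\big((\Omega-\sigma^2)+2D_2D_4\big)$. The operator $\Omega-\sigma^2$ commutes with the $D_j$ and is $O(\sqrt E\Lambda)$ on $\V$. Thus, in Lemma \ref{l:weight}, each factor $\Theta^2-1$ may be given the weight $\kappa$.

We first average out the fast rotation.

\begin{lemma}\label{l:avg}
For every $\gamma\in C^\infty(M)$ and every polynomial $p$,
\[
\langle\gamma Z^2p(\Theta)u,u\rangle=o(E),\qquad\langle\gamma Z^{*2}p(\Theta)u,u\rangle=o(E).
\]
\end{lemma}

\begin{proof}
The commutation relations give
\[
[L,Z]=2ZD_3+iD_4,\quad[L,Z^2]=4Z^2D_3+4iZD_4,\quad[L,\Theta]=-2i\sigma^{-1}D_1D_4 .
\]
For $P=\gamma Z^2\Theta p(\Theta)$, the commutator $[L,P]$ is therefore equal to $4\sigma\gamma Z^2\Theta^2p(\Theta)$, plus terms of weight at most $\sqrt E\Lambda$, $E^{3/2}\Lambda/\sigma$ or $E^{3/2}$. By \eqref{e:sizes}, these three weights are $O(\kappa\sigma E)$. We apply \eqref{e:virial}, divide by $\sigma$, and replace $\Theta^2$ by $1$ at the cost of $O(\kappa E)$. The second estimate is proved in the same way, starting from $[L,Z^*]=-2Z^*D_3-iD_4$.
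\end{proof}

Let $f\in C^\infty(M;\R)$. Our multiplier has the symbol
\[
F=f\,(h_3^2-2h_2h_4)+h_3(f_2h_1-f_1h_2).
\]
Write $\dot p=\frac12\{h_1^2+h_2^2,p\}$, so that
\[
\dot f=h_1f_1+h_2f_2,\quad\dot h_1=-h_2h_3,\quad\dot h_2=h_1h_3,\quad\dot h_3=h_1h_4,\quad\dot h_4=0 .
\]
In $\dot F$, the terms containing $h_3^2$ cancel, and we find
\[
\dot F=h_4\big(f_2h_1^2-3f_1h_1h_2-2f_2h_2^2\big)+h_3\big(f_{12}h_1^2+(f_{22}-f_{11})h_1h_2-f_{21}h_2^2\big).
\]
Since $f_{12}-f_{21}=f_3$, there are smooth functions $\gamma_3,\gamma_4$ such that $\dot F$ is the principal symbol of
\[
Q=\tfrac12(f_3LD_3-f_2LD_4)+\sum_{j=3,4}\big(\gamma_jZ^2+\overline{\gamma_j}Z^{*2}\big)D_j .
\]
Let $\widehat F$ be the symmetric part of $f\Omega+(f_2D_1-f_1D_2)D_3$. It has real coefficients, and it is a sum of monomials of weight $O(\sigma^2)$.

The operators $\frac i2[L,\widehat F]$ and $\frac12(Q+Q^*)$ are symmetric, have purely imaginary coefficients, and have the same principal symbol of order three. A symmetric operator with purely imaginary coefficients cannot have order exactly two. Hence their difference has order at most one, and so it has weight $O(\Lambda)$.

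Next, $Q$ is a sum of terms $\gamma SD_j$, where $\gamma$ is real, $j\in\{3,4\}$, and $S$ is one of $L$, $D_1^2-D_2^2$ and $D_1D_2+D_2D_1$. For such a term,
\[
(\gamma SD_j)^*-\gamma SD_j=[D_j,S]\gamma+[SD_j,\gamma]
\]
has weight $O(\sqrt E\Lambda)$. We conclude that
\begin{equation}\label{e:comm}
\tfrac i2[L,\widehat F]=Q+\text{monomials of weight }O(\sqrt E\Lambda).
\end{equation}

We may assume that $(\sigma/\Lambda,\tau/\Lambda)\to(p,q)$, and then $p^2/2+q^2=1$. We take $g=1$ or, if $p>0$,
\[
g(t)=\tfrac18(15t-10t^3+3t^5),\qquad\text{so that}\quad g(\pm1)=\pm1,\quad g'(t)=\tfrac{15}8(1-t^2)^2 .
\]
The second choice serves to separate the two signs of $D_3$. We have
\[
[L,g(\Theta)]=-2i\sigma^{-1}D_1D_4\,g'(\Theta)+\sigma^{-2}D_4^2\,g''(\Theta).
\]
This vanishes for $g=1$. For the second choice we have $\Lambda\lesssim\sigma$, so $\widehat F[L,g(\Theta)]$ has weight $O\big(\sigma^2(\sqrt E\kappa^2+\kappa)\big)=o(E\Lambda)$.

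We now apply \eqref{e:virial} to $P=\widehat Fg(\Theta)$. By \eqref{e:sizes}, $\eps\sigma^2=o(E\Lambda)$. Hence \eqref{e:comm} gives $\langle Qg(\Theta)u,u\rangle=o(E\Lambda)$. The terms with $Z^2$ and $Z^{*2}$ are $o(E\Lambda)$, by Lemma \ref{l:avg} and because $D_4=\tau+O(R)$ on $\V$. In the remaining terms we move $L$ to the left of $f_2$ and $f_3$, with an error $O(\sqrt E\Lambda)$, and use the equation of $u$. The result is
\begin{equation}\label{e:landau}
\big\langle(pf_3\Theta-qf_2)\,g(\Theta)u,u\big\rangle\longrightarrow0 .
\end{equation}

Let $\nu$ and $\nu'$ be weak limits of the measures with densities $|u|^2$ and $(\Theta u)\bar u$. Both vanish on $\omega$, by the Cauchy--Schwarz inequality, and $\nu(M)=1$. With $g=1$, \eqref{e:landau} reads
\[
p\int f_3\,d\nu'=q\int f_2\,d\nu .
\]
If $p=0$, then $\nu$ is invariant under the flow of $X_2$, which contradicts (GC). If $p>0$, the second choice of $g$, for which $g(t)\equiv t$ modulo $t^2-1$, gives
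\[
p\int f_3\,d\nu=q\int f_2\,d\nu' .
\]
Hence $\nu\pm\nu'$ is invariant under the flow of $pX_3\mp qX_2$. By (GC) both measures vanish. So $\nu=0$, a contradiction.

\subsection{Abnormal regime I: nonzero drift}\label{s:drift}
Assume (A). Then $|\tau|/\Lambda\to1$ and $\sigma/\Lambda\to0$. Replacing $u$ by $\bar u$ if necessary, we assume $\tau>0$. Using Lemma \ref{l:loc} again, we redefine $R$, the point $(E,\tau,\Omega_0,\Lambda)$ and $\V$ so that
\begin{equation}\label{e:slowR}
R\to\infty,\qquad R\le E^{1/4},\qquad R^2\sqrt E/\tau\to0 .
\end{equation}

The space $L^2(M)$ is an orthogonal sum of irreducible representations of $\G$, and $\V$ is the sum of its intersections with them. On each summand, $D_4$ and $\Omega$ are scalars $\tau'$ and $\Omega'$. If $\tau'>0$, the summand can be identified with $L^2(\R)$ in such a way that
\begin{equation}\label{e:rep}
D_2=\tau'^{1/3}\Big(\frac{x^2}2-\alpha'\Big),\qquad L=\tau'^{2/3}H(\alpha'),\qquad\alpha'=\frac{\Omega'}{2\tau'^{4/3}};
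\end{equation}
see \cite{CG,BBGL}. Set
\[
\alpha=\frac{\Omega_0}{2\tau^{4/3}},\qquad e=E\tau^{-2/3}.
\]
Then $\alpha=O(\sqrt e)$. Moreover $e$ is an eigenvalue of $H(\alpha)$, so it is bounded below by a positive constant (Lemma \ref{l:infty} below). For the summands that meet $\V$, we have $\alpha'-\alpha=O(R\tau^{-1/3})=o(\sqrt e)$.

\begin{lemma}\label{l:d}
Along a subsequence, there is $d\in\R$ with the following property. Suppose that $\alpha'=\alpha+o(\sqrt e)$ and $e'=e+o(e)$, and that the unit vectors $\varphi\in L^2(\R)$ satisfy $\|(H(\alpha')-e')\varphi\|=o(e^{1/4})$. Then
\[
e^{-1/2}\big\langle(x^2/2-\alpha')\varphi,\varphi\big\rangle\longrightarrow d .
\]
\end{lemma}

\begin{proof}
We may assume that $\alpha/\sqrt e\to\beta$ and $e\to e_0\in(0,\infty]$.

Suppose $e_0<\infty$. Then $\varphi$ is bounded in the form domain, which is compactly embedded in $L^2$. Its limit points are normalized eigenfunctions of $H(\beta\sqrt{e_0})$ for the simple eigenvalue $e_0$. The claim follows.

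Suppose $e_0=\infty$. Rescaling $x$ by $e^{1/4}$ turns $H(\alpha')/e$ into $-\hbar^2\partial_x^2+(x^2/2-\alpha'/\sqrt e)^2$, with $\hbar=e^{-3/4}$, and turns $\varphi$ into an $o(\hbar)$-quasimode. Any semiclassical measure is then an invariant probability measure on
\[
\{\xi^2+(x^2/2-\beta)^2=1\}.
\]
Since $(x^2/2-\beta)\varphi$ is bounded in $L^2$, the quantity in the lemma converges to the mean of $x^2/2-\beta$ for this measure. The level set is:
\begin{itemize}
\item a point, if $\beta=-1$;
\item one periodic orbit, if $|\beta|<1$;
\item a fixed point and two homoclinic orbits, if $\beta=1$;
\item two periodic orbits exchanged by $(x,\xi)\mapsto(-x,-\xi)$, if $\beta>1$.
\end{itemize}
In the third case, the only invariant probability measure is the Dirac mass at the fixed point. So in each case all invariant probability measures give the same mean.
\end{proof}

The lemma holds for arbitrary sequences, so it applies uniformly to the normalized components of $u$ in the summands. By \eqref{e:rep},
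\begin{equation}\label{e:mass}
E^{-1/2}\langle D_2u,u\rangle\longrightarrow d .
\end{equation}

Let $f\in C^\infty(M)$. Applying \eqref{e:virial} to $P=f$ gives $\langle(f_1D_1+f_2D_2)u,u\rangle=O(1)$. Applying it to $P=f_1D_3$, and using $i[L,D_3]=2D_1D_4$, gives $\langle f_1D_1D_4u,u\rangle=O(\sqrt E\sigma)$. Since $\sigma+R=o(\tau)$, we get $\langle f_1D_1u,u\rangle=o(\sqrt E)$, and therefore
\[
\langle f_2D_2u,u\rangle=o(\sqrt E).
\]
Thus a weak limit of the measures with densities $E^{-1/2}(D_2u)\bar u$ is invariant under the flow of $X_2$. It vanishes on $\omega$, so it is zero by (GC). By \eqref{e:mass} its total mass is $d$. Hence $d=0$.

\subsection{Abnormal regime II: zero drift}\label{s:zero}
It remains to exclude regime (A) with $d=0$. We need the following uniform form of Theorem \ref{t:mont}, proved in Section \ref{s:mont}.

\begin{prop}\label{p:slow}
For every $B>0$ there is $c_B>0$ with the following properties. Call a pair $(n,\alpha)$ \emph{slow} if $|\alpha|\le B\mu_n(\alpha)^{1/2}$ and $|\mu_n'(\alpha)|\le c_B\mu_n(\alpha)^{1/2}$.
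\begin{enumerate}
\item If $(n,\alpha)$ is slow, then $\mu_n''(\alpha)\ge c_B$.
\item If $(n,\alpha)$ and $(n+1,\alpha)$ are slow, then $\mu_{n+1}(\alpha)-\mu_n(\alpha)\ge c_B\mu_n(\alpha)^{1/4}$.
\end{enumerate}
\end{prop}

Consider the commuting operators
\[
\Xi=\frac{\Omega-\Omega_0}{2\tau},\qquad S=D_4-\tau .
\]
Their joint eigenvalues $(\xi,\zeta)$ on $\V$ are $O(R)$. From now on, spectra are viewed as subsets of the $(\xi,\zeta)$-plane. We keep $\V$ fixed. Note that Lemma \ref{l:loc}, applied with any $R'\to\infty$, gives a hidden sequence in $\V$ whose spectrum has diameter $O(R')$.

\smallskip
\emph{Step 1: the shape of the spectrum.} Set
\[
\theta=\frac{2E}{3\tau},\qquad\Phi_n(\xi)=\tau^{2/3}\mu_n(\alpha+\tau^{-1/3}\xi)-E .
\]
Take a joint eigenfunction in $\V$ that lies in a summand \eqref{e:rep} and has eigenvalue $\tau'^{2/3}\mu_n(\alpha')=E+O(\eps)$. We then say that $n$ \emph{occurs}. Let $\xi'=\tau^{1/3}(\alpha'-\alpha)$. We expand the powers of $\tau'/\tau=1+\zeta/\tau$, and use $\tau^{1/3}\alpha=O(\sqrt E)$ and \eqref{e:slowR}. This gives
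\begin{equation}\label{e:curve}
\xi'=\xi+o(1),\qquad\Phi_n(\xi')+\theta\zeta=o(1+\theta),
\end{equation}
uniformly. Let $I=[-CR,CR]$ be an interval containing all the $\xi'$.

By the Feynman--Hellmann formula, $|\mu_n'|\le2\mu_n^{1/2}$, that is, $|\Phi_n'|\le2(E+\Phi_n)^{1/2}$. Also $\theta=o(\sqrt E)$. So if $n$ occurs, \eqref{e:curve} implies $\Phi_n=O(R\sqrt E)$ on $I$. By \eqref{e:slowR}, this gives
\[
\mu_n(\alpha+\tau^{-1/3}\xi)=e+o(e^{1/4})\qquad\text{for }\xi\in I .
\]
Lemma \ref{l:d} with $d=0$ shows that all the eigenvalues satisfying this relation correspond to slow pairs, for some fixed $B$ and for large $k$. If two different indices occurred, two consecutive eigenvalues of $H(\alpha)$ would both be $e+o(e^{1/4})$, contrary to Proposition \ref{p:slow}(2). Hence a single index $n$ occurs. By Proposition \ref{p:slow}(1), the function $\Phi=\Phi_n$ satisfies
\begin{equation}\label{e:convex}
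\Phi''\ge c_B\quad\text{on }I .
\end{equation}

\smallskip
\emph{Step 2: no mass near a supporting line.}

\begin{lemma}\label{l:hardy}
Let $u\in\V$ be hidden, and let $A=p\,\Xi+qS+r$, where $p,q,r$ are real sequences with $p^2+q^2=1$. Assume that $A\ge0$ on the spectrum of $u$. Then $\|\mathbf 1_{[0,C]}(A)u\|\to0$ for every $C>0$.
\end{lemma}

\begin{proof}
We may assume that $(p,q)\to(p_0,q_0)$. Let $\phi_t$ be the flow of $Y=-p_0X_2+q_0X_4$. We have $i[S,f]=f_4$, and
\[
i[\Omega,f]=2f_3D_3-2f_2D_4-2f_4D_2+(\text{a smooth function}).
\]
Since $\sigma+R=o(\tau)$, Lemma \ref{l:weight} gives
\[
\langle i[A,f]v,v\rangle=\langle(Yf)v,v\rangle+o(\|v\|^2)\qquad\text{for }v\in\V,
\]
uniformly for $f$ in bounded subsets of $C^\infty(M)$. The group $e^{itA}$ preserves $\V$. We differentiate $\langle(|f|^2\circ\phi_{t'-t})e^{it'A}v,e^{it'A}v\rangle$ in $t'$ and integrate from $0$ to $t$. This gives, locally uniformly in $t$,
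\begin{equation}\label{e:egorov}
\|fe^{itA}v\|^2=\|(f\circ\phi_{-t})v\|^2+o(\|v\|^2).
\end{equation}

Let $f\in C_c^\infty(\omega)$. The function $z\mapsto fe^{izA}u$ is entire, and it is bounded by $\|f\|_\infty$ for $\operatorname{Im}z\ge0$. By \eqref{e:egorov}, it tends to $0$ uniformly on a small real interval around $0$. The logarithm of its norm is subharmonic. By the two-constants theorem, it therefore tends to $0$ at every point $t+i$ with $t\in\R$.

Now apply \eqref{e:egorov} to $v=e^{-A}u$. We get $\|(f\circ\phi_{-t})v\|\to0$ for all $t\in\R$ and all $f\in C_c^\infty(\omega)$. By (GC), finitely many of the open sets $\{f\circ\phi_{-t}\neq0\}$ cover $M$. Hence $\|e^{-A}u\|\to0$, which proves the lemma.
\end{proof}

\emph{Step 3: the case $\theta\to0$.} Apply Lemma \ref{l:loc} with some $R'\to\infty$ such that $\theta R'\to0$. By \eqref{e:curve}, the values $\Phi(\xi')$ on the spectrum of the new sequence $u$ lie in an interval of length $1$. By \eqref{e:convex}, the values of $\xi$ lie in at most two intervals of bounded length. Each of these values is thus at bounded distance from the smallest one, $\xi_-$, or from the largest one, $\xi_+$. Lemma \ref{l:hardy}, applied to $\Xi-\xi_-$ and to $\xi_+-\Xi$, gives $\|u\|\to0$. This is a contradiction.

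\smallskip
\emph{Step 4: the case $\inf\theta>0$.} We measure distances in the plane with the maximum norm. By \eqref{e:curve} and \eqref{e:convex}, the spectrum lies within distance $o(1)$ of the graph $\mathcal C$ of the concave function $-\Phi/\theta$ over $I$. This graph lies on one side of each of its tangents. Lemma \ref{l:hardy} therefore yields the following property.
\begin{itemize}
\item[$(*)$] For any hidden sequence in $\V$, any sequence of tangents to $\mathcal C$ and any constant $C$, the spectral component within distance $C$ of the tangent tends to $0$ in norm.
\end{itemize}
Let $m(\rho)$ be the largest norm of a spectral component of $u$ in a closed square of radius $\rho$. By $(*)$, $m(\rho)\to0$ for each fixed $\rho$. So we can choose a sequence $\rho\to\infty$ with $\rho\,m(\rho)\to0$.

The tangent to $\mathcal C$ turns by less than $\pi$ in total. We mark at most $4\rho$ points of $\mathcal C$, so that the tangent turns by at most $1/\rho$ along any arc that contains no marked point. We remove from $u$ its spectral components in the squares of radius $\rho$ centred at the marked points. This changes $u$ by $o(1)$, so the renormalized sequence is still hidden. By Lemma \ref{l:loc}, we then obtain a hidden sequence whose spectrum $\Sigma$ has diameter at most $\rho/2$ and is at distance greater than $\rho$ from every marked point.

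The curve $\mathcal C$ consists of at most two monotone branches. On one branch, consider the smallest arc containing all the points of the branch within distance $1$ of $\Sigma$. By monotonicity, this arc lies in the rectangle spanned by its endpoints. All its points are thus within distance $\rho/2+1\le\rho$ of $\Sigma$, so it contains no marked point. It has length $O(\rho)$ and turns by at most $1/\rho$. Hence it lies at bounded distance from one of its tangents.

It follows that $\Sigma$ lies at bounded distance from the union of two tangents to $\mathcal C$. By $(*)$, the norm of our hidden sequence tends to $0$, a contradiction.

All the regimes are now excluded. There is no hidden sequence, and Theorem \ref{t:res} is proved. \qed

\section{Theorem \ref{t:obs}: proofs of observability}\label{s:pos}

Let $A\ge0$ be a self-adjoint operator on $L^2(M)$ with compact resolvent, and consider observation from $\omega$. We use the following abstract results.
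\begin{enumerate}
\item[(a)] If $\|u\|^2\le m\|u\|_{L^2(\omega)}^2+m'\|(A-E)u\|^2$ for all $u\in D(A)$ and $E\in\R$, then $i\partial_tu=Au$ is observable in every time $T>\pi\sqrt{m'}$ (\cite{BZ}, \cite[Theorem 5.1]{Mi05}).
\item[(b)] If $i\partial_tu=Au$ is observable in some time and $r>1$, then $i\partial_tu=A^ru$ is observable in every time \cite[Corollary 3.9]{Mi12}.
\item[(c)] Under the assumptions of (b), the equation $\partial_tu+A^ru=\mathbf 1_\omega g$ is null-controllable in every time \cite[Corollary 2]{DM}.
\item[(d)] Let $0\le q\in L^\infty(M)$. If $i\partial_tu=Au$ is observable in some time by the operator $\sqrt q$, then the solutions of $\partial_t^2u+Au+q\partial_tu=0$ decay as in Corollary \ref{c:dis}(2), with $A$ in place of $L$ \cite[Theorem 2.3]{AL}.
\end{enumerate}
By Theorem \ref{t:res} and (a), the equation $i\partial_tu=Lu$ is observable in some time. Thus the infimum $T_{\inf}$ of the observability times is finite. Then (b) gives Point (1) of Theorem \ref{t:obs}, while (c) and (d) give Corollary \ref{c:dis}.

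\section{Theorem \ref{t:obs}: proofs of non-observability}\label{s:neg}

We show that $T_{\inf}>0$ by cutting off the travelling waves of the Heisenberg group \cite{BGX}. Around a point of $M\setminus\overline\omega$, take coordinates centred at this point in which \eqref{e:fields} holds. For $\eta>0$, set
\[
z=x_3-t-\tfrac12x_1x_2+\tfrac i4(x_1^2+x_2^2)+i\eta,\qquad v_\eta=\eta\,z^{-2}.
\]
We have $(X_1-iX_2)z=0$ and $(X_1+iX_2)(X_1-iX_2)=\Delta-iX_3$. Hence $Lv_\eta=-i\partial_{x_3}v_\eta=i\partial_tv_\eta$. By scaling, the norm of $v_\eta$ in $L^2(dx_1dx_2dx_3)$ is a finite positive constant, and its mass concentrates at $(0,0,t)$ as $\eta\to0$.

Let $u_\eta=\chi(x_1,x_2,x_3)\chi_1(x_4)v_\eta$, where the cutoffs equal $1$ near the origin and their product is supported in the chart, outside $\overline\omega$. Choose $T_0>0$ such that $\chi=1$ near the segment $\{(0,0,t):0\le t\le T_0\}$.

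We estimate $(i\partial_t-L)u_\eta$ for $t\in[0,T_0]$. The terms in which $\chi$ is differentiated are $O(\eta)$. The others are bounded pointwise by
\[
C\big(x_1^2|X_2v_\eta|+x_1^4|v_\eta|\big)\le C\eta\big(|z|^{-3/2}+1\big),
\]
because $x_1^2+x_2^2\le4|z|$. Since $\int|z|^{-3}dx_1dx_2dx_3=O(\eta^{-1})$, we obtain $\|(i\partial_t-L)u_\eta\|=O(\eta^{1/2})$.

By Duhamel's formula, $e^{-itL}u_\eta(0)$ tends to $0$ in $L^2(\omega)$, uniformly on $[0,T_0]$, while $\|u_\eta(0)\|$ has a positive limit. Hence $T_{\inf}\ge T_0$, and Point (2) is proved.

Finally, suppose that $i\partial_tu=L^su$ were observable in some time, for some $s<1$. Then (b), with $A=L^s$ and $r=1/s$, would give $T_{\inf}=0$. This proves Point (3). \qed

\section{Proof of Theorem \ref{t:mont} and Proposition \ref{p:slow}}\label{s:mont}

In this section $a=x^2/2-\alpha$.

\begin{lemma}\label{l:infty}
We have $\mu_0(\alpha)\to\infty$ as $|\alpha|\to\infty$. In particular, $\inf\mu_0>0$.
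\end{lemma}

\begin{proof}
Let $\varphi$ be the real ground state, normalized in $L^2(\R)$. Then
\[
\int(a\tanh x)'\varphi^2=-2\int a\tanh x\;\varphi\varphi'\le\|a\varphi\|^2+\|\varphi'\|^2=\mu_0,
\]
so $\int x\tanh x\;\varphi^2\le\mu_0+\mu_0^{1/2}$. If $\mu_0$ were bounded along a sequence with $|\alpha|\to\infty$, half of the mass of $\varphi$ would stay in a fixed bounded interval. This contradicts $\|a\varphi\|^2\le\mu_0$. The last claim follows since $\mu_0$ is continuous and positive.
\end{proof}

\subsection{A formula for the second derivative}
Fix $n$, write $\mu=\mu_n$, and let $\varphi$ be a real eigenfunction depending analytically on $\alpha$. It is even or odd. We work on $(0,\infty)$, normalize $\int_0^\infty\varphi^2=1$, and write $\langle g\rangle=\int_0^\infty g\varphi^2$. Set
\[
\delta=\langle a\rangle=-\tfrac12\mu',\qquad\tilde a=a-\delta,\qquad\psi=\partial_\alpha\varphi .
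\]
The functions $\varphi$ and $\psi$ are in the Schwartz class. Primes on $\mu$ denote derivatives in $\alpha$, and all other primes denote derivatives in $x$. Differentiation in $\alpha$ gives
\begin{equation}\label{e:psi}
(H(\alpha)-\mu)\psi=2\tilde a\varphi,\qquad\int_0^\infty\varphi\psi=0,\qquad\tfrac12\mu''=1-2\int_0^\infty\tilde a\varphi\psi .
\end{equation}
Introduce $J=\varphi\psi'-\varphi'\psi$ and $G=\varphi'^2+(\mu-a^2)\varphi^2$. Then $J'=-2\tilde a\varphi^2$ and $G'=-2xa\varphi^2$, so
\begin{equation}\label{e:JG}
J(x)=2\int_x^\infty\tilde a\,\varphi^2dt,\qquad G(x)=2\int_x^\infty t\,a\,\varphi^2dt .
\end{equation}
The function $\tilde a$ is increasing and $\langle\tilde a\rangle=0$. Therefore $J(0)=0$ and $J>0$ on $(0,\infty)$.

\begin{lemma}\label{l:formula}
Assume that $G>0$ on $[0,\infty)$ and that $\rho=J/G$ is bounded. Then
\[
\tfrac12\mu''=\big\langle(1-x\rho)^2+a\rho^2\big\rangle+\int_0^\infty G\rho'^2 .
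\]
\end{lemma}

\begin{proof}
Let $m=\tilde a-xa\rho$, so that $G\rho'=-2m\varphi^2$. The function $U=\varphi'\psi'+(\mu-a^2)\varphi\psi$ satisfies
\[
U'=-2\tilde a\varphi\varphi'-2xa\varphi\psi,\qquad\varphi U=J\varphi'+G\psi .
\]
Hence $\rho'U=-2m\varphi(\rho\varphi'+\psi)$, and
\[
(\rho U)'=-2\tilde a\varphi\psi-(2\tilde a\rho-xa\rho^2)(\varphi^2)' .
\]
We integrate over $(0,\infty)$ and integrate the last term by parts. There are no boundary terms, because $\rho(0)=0$ and $\rho$ is bounded. With \eqref{e:psi}, this gives
\[
\tfrac12\mu''=1-\big\langle(2\tilde a\rho-xa\rho^2)'\big\rangle .
\]
Finally, $(2\tilde a\rho-xa\rho^2)'=2x\rho-x^2\rho^2-a\rho^2+2m\rho'$, and $-2m\rho'\varphi^2=G\rho'^2$.
\end{proof}

Only the term $\langle a\rho^2\rangle$ has no evident sign. Its sign is determined in Step 3 below.

\subsection{Proof of Proposition \ref{p:slow}}
Assume that $|\alpha|\le B\mu^{1/2}$ and that $|\delta|/\mu^{1/2}$ is small. The constants $c,C>0$ below depend only on $B$.

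\smallskip
\emph{Step 1: moments.} The virial identity $\int_0^\infty\varphi'^2=\langle x^2a\rangle$, together with $x^2=2(a+\alpha)$, gives
\[
\mu=3\langle a^2\rangle+2\alpha\delta .
\]
Multiplying the eigenvalue equation by $a^2\varphi$ gives
\[
\langle a^4\rangle\le\mu\langle a^2\rangle+\langle x^2\rangle\le C\mu^2,
\]
where we used Lemma \ref{l:infty}.

We now take $\mu^{1/4}$ as the unit of length, and let $P$ be the density of the probability measure $\varphi^2dx$ in the new variable. We divide $a$, $\tilde a$, $\alpha$, $\delta$ and $J$ by $\mu^{1/2}$, and $G$ by $\mu^{3/4}$. Then \eqref{e:JG} holds with $P$ in place of $\varphi^2$, and the quantities $x\rho$ and $a\rho^2$ are unchanged. In these units, $|\alpha|\le B$, $\delta$ is small, and
\[
\langle\tilde a\rangle=0,\qquad\langle\tilde a^2\rangle\ge\tfrac15,\qquad\langle\tilde a^4\rangle\le C .
\]
By H\"older's inequality, $\langle\tilde a_+\rangle=\langle\tilde a_-\rangle\ge c_1$ for some constant $c_1>0$.

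Let $x_0<x_1<x_2$ be the points where $\tilde a$ equals $0$, $c_1/4$ and $c_1/2$. Then $c\le x_1<x_2\le C$ and $x_2-x_1\ge c$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:inner}
\int_0^{x_0}P\ge c .
\end{equation}
Moreover $J\ge J(x_2)\ge c_1$ on $[x_0,x_2]$.

\smallskip
\emph{Step 2: comparison with the critical case.} Define
\[
K(x)=\int_x^\infty J,\qquad G_0(x)=2\int_x^\infty t\,\tilde aP\,dt=xJ+K,\qquad\rho_0=\frac J{G_0}.
\]
Then $K>0$ everywhere, $K\ge c$ on $[0,x_1]$, and $J,G_0\le C$. It follows that $x\rho_0\le1$ and $\rho_0\le C$ on $[0,\infty)$.

We have $G-G_0=2\delta\int_x^\infty tP$. This is $O(|\delta|G_0)$: on $[0,x_1]$ because $G_0\ge c$, and on $[x_1,\infty)$ because $\tilde a\ge c_1/4$. So, for small $\delta$,
\begin{equation}\label{e:G0}
G>0,\qquad G(0)\ge c,\qquad\rho=\rho_0(1+O(\delta)).
\end{equation}
Lemma \ref{l:formula} therefore applies, and gives
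\[
\tfrac12\mu''\ge\big\langle(K/G_0)^2\big\rangle+\langle\tilde a\rho_0^2\rangle-C|\delta| .
\]
By \eqref{e:inner}, the first term on the right is at least $c$.

\smallskip
\emph{Step 3: the sign of the second term.} Let
\[
\Psi(x)=\int_0^{J(x)}\frac{j^2}{(xj+K(x))^2}\,dj .
\]
Since $K'=-J$,
\[
\Psi'=J'\rho_0^2+\int_0^J\frac{2j^2(J-j)}{(xj+K)^3}\,dj\;\ge\;-2\tilde aP\rho_0^2 .
\]
We have $\Psi(0)=0$, and $0\le\Psi\le J/x^2\to0$ at infinity. Integration gives $\langle\tilde a\rho_0^2\rangle\ge0$. Hence $\frac12\mu''\ge c-C|\delta|$, which proves Point (1).

\smallskip
\emph{Step 4: the gap.} We return to the original units, in which \eqref{e:G0} says that $G(0)\ge c\mu^{3/4}$. Let $(n,\alpha)$ and $(n+1,\alpha)$ be slow. By Lemma \ref{l:infty}, we may assume $\mu_{n+1}\le2\mu_n$.

One of the two eigenfunctions, $\varphi_{\rm o}$, is odd, and the other, $\varphi_{\rm e}$, is even. The bound on $G(0)$ gives
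\[
\varphi_{\rm o}'(0)^2\ge c\mu_n^{3/4},\qquad\varphi_{\rm e}(0)^2\ge c\mu_n^{-1/4}.
\]
By Green's formula on the half-line,
\[
c\mu_n^{1/4}\le|\varphi_{\rm o}'(0)\varphi_{\rm e}(0)|=(\mu_{n+1}-\mu_n)\Big|\int_0^\infty\varphi_{\rm o}\varphi_{\rm e}\Big|\le\mu_{n+1}-\mu_n .
\]
This proves Point (2). \qed

\subsection{End of the proof of Theorem \ref{t:mont}}
By Lemma \ref{l:infty}, $\mu_n$ attains its minimum, so it has a critical point. Every critical point gives a slow pair if $B$ is large enough. By Proposition \ref{p:slow}(1), every critical point is thus a nondegenerate local minimum. Two of them would be separated by a local maximum, which is impossible. \qed

\end{document}
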